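# Primitivity of permutation groups in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Las Vegas algorithm that decides whether a transitive group generated by $d$ permutations of $n$ points is primitive, and finds a minimal block, in expected time $O(dn\log n+n\log^8 n)$. For arbitrary groups the best bound has been quadratic in $n$ since 1975. We view minimal blocks as the terminal strongly connected components of an implicit directed hypergraph and find them by Allamigeon's contraction principle. To access the hypergraph, we prove that any group action on $N$ points can be turned into an expander by a random straight-line program whose length is polylogarithmic in $N$, whatever the order of the group. We also solve transitive simultaneous conjugacy deterministically in time $O(dn\log^2 n)$. This refutes a conjecture of Kawarabayashi, Mohar, Nedela and Zeman on map isomorphism.

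## 1. Introduction

Let $G=\langle s_1,\dots,s_d\rangle\le \mathrm{Sym}(\Omega)$ be transitive, with $|\Omega|=n\ge2$. A *block* is a nonempty set $\Delta\subseteq\Omega$ such that every image $\Delta^g$ equals $\Delta$ or is disjoint from it. A *minimal block* is one that is inclusion-minimal among the blocks with at least two points. The group is *primitive* if $\Omega$ itself is a minimal block.

We work on a word RAM that can draw uniform random integers. The input has size $dn$.

### Previous results

- Atkinson [2] tests primitivity in time $O(dn^2)$. Beals [8] describes this in 2025 as the fastest known algorithm for arbitrary groups. Random subproducts [4] allow one to replace $d$ by $O(\log n)$, but the time stays quadratic.
- Beals [7] and Schönert and Seress [18] achieve $O(n\log^3|G|+dn\log|G|)$. This is nearly linear for small groups, but $\log|G|$ can be of order $n\log n$.
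- Beals [8] achieves $O(n\log^5n+dn\log^2n)$, except when every primitive action of $G$ on a block system is "large", with socle a power of an alternating group. The analysis relies on the classification of finite simple groups.
- Beals [8] also handles some large cases in time $O(n^{5/3}\log^3n+dn^{4/3}\log n)$. The remaining cases include $A_n$ and $S_n$, and he concludes: "It seems that improving upon Atkinson's $O(n^2)$ for these cases will require a new idea."

### New results

Throughout, $c\ge1$ is an arbitrary fixed constant.

**Theorem A.** Let $G$ be any transitive group as above, and let $\alpha\in\Omega$.

1. A Las Vegas algorithm finds a minimal block containing $\alpha$, and hence decides primitivity, in expected time $O(dn\log n+n\log^8n)$. Its answer is always correct.
2. Within the same time bound, a Monte Carlo algorithm finds all minimal blocks containing $\alpha$ and all orbits of the stabilizer $G_\alpha$. It errs with probability at most $n^{-c}$.

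The bound is within a polylogarithmic factor of the input size, and the proof does not use the classification. The main new tool is the following theorem. A *straight-line program* is a sequence of multiplications and inversions applied to the generators, the identity and earlier results.

**Theorem B.** For all integers $d\ge1$ and $\ell\ge10$ there is an explicit random straight-line program of length $O(d\ell+\ell^8)$, with outputs $w_1,\dots,w_m$, that has the following property. Suppose that $G=\langle s_1,\dots,s_d\rangle$ acts on a set $X$ with $|X|\le e^\ell$. Then, with probability at least $1-e^{-\ell}$, the lazy random walk driven by $w_1^{\pm1},\dots,w_m^{\pm1}$ has spectral gap at least $1/6$ on every $G$-orbit in $X$.

The reachability lemma of Babai and Szemerédi [6] and the random generation algorithms of Babai [3] and Dixon [12] use a number of operations polynomial in $\log|G|$. Theorem B replaces $|G|$ by the size of the set acted on.

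**Corollary C.** One can test whether $G$ is $k$-transitive in time $O(dnk\log n+n(k\log n)^8)$. One can test whether $G\ge A_n$ in time $O(dn\log n+n\log^8n)$. In both tests the answer "yes" is always correct, and the error probability is at most $n^{-c}$.

The second test uses the classification. To my knowledge, earlier rigorous bounds for these tasks, obtained by the methods of [4], are at least quadratic in $n$. Faster tests such as [20] presuppose a supply of random elements.

The last result has a separate, deterministic proof, which also works by descending to a block.

**Theorem D.** Given two $d$-tuples of permutations of $n$ points, each generating a transitive group, one can decide whether they are simultaneously conjugate, and find a conjugating permutation, in deterministic time $O(dn\log^2n)$.

The previous bound, due to Brodnik, Malnič and Požar [9], is $O(n^2\log d/\log n+dn\log n)$. Isomorphism of maps on surfaces is a special case with $d\le3$. Kawarabayashi, Mohar, Nedela and Zeman [14, Conjecture 1.2] conjectured that it admits no $O(n^{2-\varepsilon})$ algorithm when the genus is unrestricted. Theorem D solves it in time $O(n\log^2n)$.

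### Method and credit

Allamigeon [1] showed that the terminal components of a directed hypergraph can be found without computing reachability from every vertex. One runs a depth-first search, contracts cycles, and follows a hyperarc only when its whole tail lies in one contracted class.

Section 2 applies this principle to a hypergraph with about $n^2$ hyperarcs and inspects only $O(n\log n)$ of them. Schönert and Seress [18] use a closely related search, with the same number of evaluations, to find one block. The hypergraph formulation yields all minimal blocks. It also shows that only two pieces of data are needed: the orbits of $G_\alpha$, and short words carrying $\alpha$ to each point. Both can be obtained from elements that are random only on the $n^2$ pairs of points, and Theorem B supplies such elements.

The proof of Theorem B alternates powering with sparsification, as in [15, 16, 17]. The program resembles product replacement [11]. The difficulty is that sparsification must retain whole permutations, and a direct sampling argument makes their number grow in every round. We avoid this by finding a matrix variance that is almost preserved by both operations (Lemmas 5 and 6).

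## 2. Minimal blocks as terminal components

Fix $\alpha\in\Omega$ and put $V=\Omega\setminus\{\alpha\}$. Fix a *transversal*, that is, elements $t_\beta\in G$ with $\alpha^{t_\beta}=\beta$. Let $\mathrm{Bl}(\beta)$ be the smallest block containing $\alpha$ and $\beta$.

Define a directed hypergraph $\mathcal H$ on $V$ with the hyperarcs

$$\{\beta\}\to\beta^h\quad(h\in G_\alpha),\qquad\qquad \{\beta,\gamma\}\to\gamma^{t_\beta}\quad(\gamma^{t_\beta}\ne\alpha),$$

where $\beta=\gamma$ is allowed. A set is *closed* if it contains the head of every hyperarc whose tail it contains. As in [1], the vertices *reachable* from $\beta$ form the least closed set containing $\beta$. A *terminal component* is a closed set whose vertices all reach one another.

**Lemma 1.** The block $\mathrm{Bl}(\beta)$ is the orbit of $\alpha$ under $\langle G_\alpha,t_\beta\rangle$. A set $C\subseteq V$ is closed if and only if $C\cup\{\alpha\}$ is a block. Hence a nonempty set $C$ is a terminal component if and only if $C\cup\{\alpha\}$ is a minimal block.

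*Proof.* We use the standard fact that the blocks containing $\alpha$ are the orbits $\alpha^H$ with $G_\alpha\le H\le G$. Such a block is preserved by every element that maps $\alpha$ into it. This proves the first claim and shows that blocks give closed sets.

Conversely, let $C$ be closed. Then $C\cup\{\alpha\}$ is preserved by $G_\alpha$ and by every $t_\beta$ with $\beta\in C$. It is therefore the orbit of $\alpha$ under the group these generate, so it is a block. The last claim follows because the set reachable from $\beta$ is $\mathrm{Bl}(\beta)\setminus\{\alpha\}$. ∎

**The contraction algorithm.** The input is a partition of $V$ into *classes*, each contained in an orbit of $G_\alpha$. Every class $C$ has a pivot $p(C)\in C$, initially arbitrary, and a list $U(C)$ of untested elements, initially all of $C$. A class is *fresh*, *on the stack*, or *finished*. At the start all classes are fresh.

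Repeat the following until every class is finished. If the stack is empty, push a fresh class. Let $C$ be the top class.

1. If $U(C)$ is empty, **report** $C$, mark all classes on the stack finished, and empty the stack.
2. Otherwise take $\gamma\in U(C)$ and compute $\delta=\gamma^{t_{p(C)}}$.
   - **(a)** If $\delta\in C\cup\{\alpha\}$, delete $\gamma$ from $U(C)$.
   - **(b)** If $\delta$ lies in a fresh class, push that class.
   - **(c)** If $\delta$ lies in a finished class, mark all classes on the stack finished and empty the stack.
   - **(d)** If $\delta$ lies in a lower class $C'$ of the stack, merge $C'$ with all classes above it. The merged class inherits the pivot and list of its largest constituent. Append all elements of the other constituents to this list.

**Lemma 2.** Suppose that any image $\gamma^{t_\beta}$ can be computed in time $\tau\ge 1$. Then the algorithm runs in time $O(\tau n\log n)$ and reports at least one class. Moreover:

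1. If $C$ is reported and $C\cup\{\alpha\}$ is a block, then this block is minimal.
2. If the initial classes are the orbits of $G_\alpha$ on $V$, then the reported classes are exactly the terminal components of $\mathcal H$.

*Proof.* An element is appended to a list, or has its class label changed, only when the size of its class at least doubles. So there are $O(n\log n)$ such operations, and case (a) occurs $O(n\log n)$ times. Every other case occurs at most $n$ times. When the stack is first emptied no class is finished yet, so this happens through a report.

The algorithm maintains two invariants.

- The function $\mathrm{Bl}$ is constant on each class $C$. Its value $\mathrm{Bl}(C)$ decreases weakly, under inclusion, from the bottom of the stack to the top.
- We have $\gamma^{t_{p(C)}}\in C\cup\{\alpha\}$ for all $\gamma\in C\setminus U(C)$.

The second is immediate. For the first, note that $\mathrm{Bl}$ is constant on $G_\alpha$-orbits. In step 2 both $p(C)$ and $\gamma$ lie in $\mathrm{Bl}(C)$, hence so does $\delta$. Thus $\mathrm{Bl}(\delta)\subseteq\mathrm{Bl}(C)$, which justifies a push. In case (d) it gives $\mathrm{Bl}(C')\subseteq\mathrm{Bl}(C)$, so all the merged classes have the same value.

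If $C\cup\{\alpha\}$ is a block, the first invariant shows that it equals $\mathrm{Bl}(\beta)$ for every $\beta\in C$. This proves (1).

For (2), let $C$ be reported. Then $C\cup\{\alpha\}$ is preserved by $G_\alpha$ and by $t_{p(C)}$, so it contains $\mathrm{Bl}(C)$ by Lemma 1. It is also contained in $\mathrm{Bl}(C)$. Hence it is a block, and it is minimal by (1).

Conversely, by induction on time, $\mathrm{Bl}(D)$ contains a reported class whenever $D$ is finished. In the end all classes are finished. So every minimal block through $\alpha$ contains $C\cup\{\alpha\}$ for some reported $C$, and therefore equals it. ∎

## 3. Probabilistic tools

The first lemma is a standard argument from [4].

**Lemma 3.** Let a group $H$ act on a finite set $X$, and let $h$ be a random element of $H$. Suppose that $\Pr[A^h\ne A]\ge p$ whenever $A$ is a nonempty subset of an orbit $O$ with $|A|\le|O|/2$. Then $q$ independent copies of $h$ generate a group with the same orbits as $H$, except with probability at most $|X|(1-p/2)^q$.

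*Proof.* Let $e_j$ be the number of orbits of the group generated by the first $j$ copies, minus the number of $H$-orbits. If an $H$-orbit is split into $i$ parts, at least $i-1$ of them have at most half its size. So the hypothesis applies to at least $e_j$ parts.

Each part that the next copy does not preserve is merged with another part. The number of parts thus drops by at least half the number of parts not preserved. Hence $\mathbb E e_{j+1}\le(1-p/2)\,\mathbb Ee_j$, and Markov's inequality finishes the proof. ∎

We write $\|\cdot\|$ for the operator norm and $\preceq$ for the positive semidefinite order.

**Matrix Freedman inequality** (Tropp [19, Corollary 1.3]). Let $D_1,\dots,D_K$ be a martingale difference sequence of real square matrices of dimension at most $N$. Suppose that almost surely $\|D_i\|\le\rho$ for all $i$, and that both $\sum_i\mathbb E_{i-1}D_iD_i^T$ and $\sum_i\mathbb E_{i-1}D_i^TD_i$ have norm at most $\sigma^2$. Then

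$$\Pr\Big[\Big\|\sum_iD_i\Big\|\ge u\Big]\le2N\exp\Big(-\frac{u^2/2}{\sigma^2+\rho u/3}\Big).\tag{1}$$

In particular, let $A_1,\dots,A_m$ be independent copies of a symmetric matrix $A$ with $0\preceq A\preceq BI$ and $\mathbb EA\preceq aI$. Apply (1) with $D_j=A_j-\mathbb EA$, $\rho=B$ and $\sigma^2=maB$. For $0<\varepsilon\le1$ this gives

$$\Pr\Big[\Big\|\frac1m\sum_jA_j-\mathbb EA\Big\|\ge\varepsilon a\Big]\le2N\exp\Big(-\frac{m\varepsilon^2a}{3B}\Big).\tag{2}$$

## 4. Proof of Theorem B

### The program

The *lazy measure* of a list of group elements is the following distribution. With probability $1/2$ take the identity. Otherwise take a uniform entry of the list, and invert it with probability $1/2$. Put

$$B=1000\ell^2,\qquad K=12B,\qquad m=200B\ell^3,\qquad\varepsilon=\frac1{4\ell}.$$

- Generation $0$ consists of $8\ell$ independent random subproducts $s_1^{e_1}\cdots s_d^{e_d}$, where the $e_i$ are independent fair bits.
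- For $j=1,\dots,\ell$, generation $j$ consists of $m$ independently drawn elements. Each is a product of $K$ independent samples from the lazy measure of generation $j-1$.

The output is generation $\ell$. The length of the program is $O(d\ell+\ell mK)=O(d\ell+\ell^8)$.

### Three parameters

Let $N=|X|\le e^\ell$. Let $W$ be the space of real functions on $X$ that sum to zero on every $G$-orbit. We may assume $W\neq0$. We identify $g\in G$ with the orthogonal operator $(gf)(x)=f(x^g)$ on $W$. This identification respects products.

Let $\mu$ be the lazy measure of a list $w_1,\dots,w_q$, and put $P=\mathbb E_{g\sim\mu}\,g$. Then $P$ is symmetric, $0\preceq P\preceq I$, and

$$L:=I-P=\frac1{4q}\sum_{j=1}^q(w_j-I)^T(w_j-I).\tag{3}$$

For a positive definite operator $A$ define

$$Q_A(g)=(g-I)A^{-1}(g-I)^T.$$

Then $\|Q_A(g)\|=\|(g-I)A^{-1/2}\|^2$. Since $g^{-1}-I=-g^{-1}(g-I)$, we also have $\|Q_A(g^{-1})\|=\|Q_A(g)\|$.

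The *parameters* of $\mu$ are

$$\lambda=\lambda_{\min}(L),\qquad b=\max_{g\in\operatorname{supp}\mu}\|Q_L(g)\|,\qquad r=\big\|\mathbb E_{g\sim\mu}Q_L(g)\big\|,$$

where $b$ and $r$ are defined when $\lambda>0$. We must show that the last generation has $\lambda\ge1/6$. We show that $\lambda$ grows geometrically while $b$ and $r$ stay small.

**Lemma 4 (start).** With probability at least $1-e^{-1.3\ell}$, generation $0$ has $\lambda\ge e^{-3\ell}$, $b\le32\ell$ and $r\le16\ell$.

*Proof.* A random subproduct lies outside any given proper subgroup $J<G$ with probability at least $1/2$ [4]. Indeed, take the last $i$ with $s_i\notin J$ and fix all bits other than $e_i$. At most one value of $e_i$ puts the product in $J$.

Applying this to set stabilizers shows that Lemma 3 holds with $p=1/2$. So generation $0$ generates a group with the same orbits as $G$, except with probability $N(3/4)^{8\ell}\le e^{-1.3\ell}$. Assume that it does.

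Let $f\in W$ be a unit vector. Some $x$ has $|f(x)|\ge N^{-1/2}$, and some $y$ in the same orbit has $f(x)f(y)\le0$. Join them by a simple path with edges of the form $\{z,z^{w_j}\}$. Cauchy–Schwarz along this path gives

$$\sum_j\|(w_j-I)f\|^2\ge\frac{(f(x)-f(y))^2}{N}\ge N^{-2}.$$

By (3), $\lambda\ge1/(32\ell N^2)\ge e^{-3\ell}$. Also by (3), $(w_j-I)^T(w_j-I)\preceq32\ell L$, so $b\le32\ell$. The identity has mass at least $1/2$, so $r\le16\ell$. ∎

**Lemma 5 (powering).** Suppose that $\mu$ has $\lambda>0$, $b\le3B$ and $r\le50\ell$. Let $w=g_1\cdots g_K$ with independent $g_i\sim\mu$, and put $M=I-P^K$. Then

$$\mathbb E\,Q_M(w)\preceq(r+1)I\qquad\text{and}\qquad\Pr\big[\|Q_M(w)\|>B\big]\le e^{-6\ell}.$$

*Proof.* For $0\le x<1$ we have $Kx^K(1-x)\le1-x^K\le K(1-x)$. Consequently

$$\frac1{K(1-x)}\le\frac1{1-x^K}=1+\frac{x^K}{1-x^K}\le1+\frac1{K(1-x)}.$$

Applying this to the eigenvalues of $P$ gives

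$$M^{-1}=(KL)^{-1}+F,\qquad0\preceq F\preceq I.\tag{4}$$

*The expectation.* Let $\Phi(A)=\mathbb E_{g\sim\mu}\,gAg^T$. This linear map preserves $\preceq$ and fixes $I$. By independence, $\mathbb E\,wAw^T=\Phi^K(A)$. Expanding $Q$, and using $\mathbb Eg=I-L$ and $\mathbb Ew=I-M$, we obtain

$$R:=\mathbb E\,Q_L(g)=\Phi(L^{-1})-L^{-1}+2I,\qquad\mathbb E\,Q_M(w)=\Phi^K(M^{-1})-M^{-1}+2I.$$

The first identity telescopes to

$$\Phi^K(L^{-1})-L^{-1}=\sum_{i=0}^{K-1}\Phi^i(R)-2KI.$$

Substituting (4) into the second identity now gives

$$\mathbb E\,Q_M(w)=\frac1K\sum_{i=0}^{K-1}\Phi^i(R)+\Phi^K(F)-F\preceq(r+1)I.$$

*The tail.* Put $Y(g)=(g-I)L^{-1/2}$. For $g\sim\mu$ we have

$$\|Y\|\le\sqrt b,\qquad\mathbb E\,YY^T=R\preceq rI,\qquad\mathbb E\,Y^TY=L^{-1/2}(2I-2P)L^{-1/2}=2I.$$

Subtracting the mean from $Y$ can only decrease these two second moments in the order $\preceq$. Define the martingale differences

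$$D_i=K^{-1/2}\,g_1\cdots g_{i-1}\,\big(Y(g_i)-\mathbb EY\big)\,P^{K-i}.$$

We have $Y(g)-\mathbb EY=(g-P)L^{-1/2}$, and $P$ commutes with $L$. So the sum telescopes:

$$\sum_{i=1}^KD_i=(w-P^K)(KL)^{-1/2}.$$

The $g_i$ are orthogonal and $\|P\|\le1$. Hence

$$\|D_i\|\le2\sqrt{b/K}\le1,\qquad\mathbb E_{i-1}D_iD_i^T\preceq\frac rKI,\qquad\mathbb E_{i-1}D_i^TD_i\preceq\frac2KI.$$

Apply (1) with $\rho=1$, $\sigma^2=50\ell$ and $u=30\ell$. It gives $\|\sum_iD_i\|<30\ell$, except with probability $2Ne^{-7.5\ell}\le e^{-6\ell}$.

Since $M^2\preceq M\preceq KL$, we have $\|(P^K-I)(KL)^{-1/2}\|\le1$. Outside the exceptional event, therefore, $\|(w-I)(KL)^{-1/2}\|\le30\ell+1$. By (4),

$$\|Q_M(w)\|\le(30\ell+1)^2+\|w-I\|^2\le(30\ell+1)^2+4\le B.\qquad∎$$

**Lemma 6 (one generation).** Suppose that $\mu$ has $\lambda\ge e^{-3\ell}$, $b\le3B$ and $r\le50\ell$. Let $\mu'$ be the lazy measure of $m$ independent copies $w_1,\dots,w_m$ of the product $w$ in Lemma 5. With probability at least $1-5e^{-3\ell}$, the parameters of $\mu'$ satisfy

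$$\lambda'\ge\tfrac16\min(K\lambda,1),\qquad b'\le3B,\qquad r'\le(1+1/\ell)(r+1).$$

*Proof.* Put $Z=(w-I)M^{-1/2}$, and let $\chi$ be the indicator of the event $\|Z\|^2\le B$. Consider

$$S=\chi\,Z^TZ,\qquad T=\chi\,\frac{Q_M(w)+Q_M(w^{-1})}2.$$

Both lie between $0$ and $BI$.

We have $\mathbb E\,Z^TZ=2I$. Since $M\succeq L$, we always have $\|Z\|^2\le4e^{3\ell}$. By Lemma 5, $\Pr[\chi=0]\le e^{-6\ell}$. So truncation changes the mean by at most $4e^{-3\ell}\le2\varepsilon$ in norm, and

$$(2-2\varepsilon)I\preceq\mathbb ES\preceq2I.$$

The elements $w$ and $w^{-1}$ have the same distribution, so Lemma 5 also gives $\mathbb ET\preceq(r+1)I$.

Let $S_j,T_j,\chi_j$ be the values at $w_j$. Apply (2) to $S$ with $a=2$ and to $T$ with $a=r+1$. As $m\varepsilon^2/(3B)\ge4\ell$, each application fails with probability at most $2e^{-3\ell}$. Moreover, some $\chi_j$ vanishes with probability at most $me^{-6\ell}\le e^{-3\ell}$, because $\ell\ge10$. Outside these events, all $\chi_j=1$ and

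$$\frac1m\sum_jS_j\succeq(2-4\varepsilon)I,\qquad\frac1m\sum_jT_j\preceq(1+\varepsilon)(r+1)I.$$

By (3), the operator $L'$ of $\mu'$ satisfies

$$L'=\frac14M^{1/2}\Big(\frac1m\sum_jS_j\Big)M^{1/2}\succeq\frac{1-2\varepsilon}2M\succeq\frac13M.\tag{5}$$

By (4), $\lambda_{\min}(M)\ge K\lambda/(1+K\lambda)\ge\frac12\min(K\lambda,1)$. This gives the bound on $\lambda'$.

Inverting (5) shows that $Q_{L'}(g)\preceq\frac2{1-2\varepsilon}Q_M(g)\preceq 3Q_M(g)$ for every $g$. Since all $\chi_j=1$, it follows that $b'\le3B$.

Finally, $\mathbb E_{g\sim\mu'}Q_M(g)=\frac1{2m}\sum_jT_j$. Using $\varepsilon\le1/8$, we conclude that

$$r'\le\frac{1+\varepsilon}{1-2\varepsilon}(r+1)\le(1+4\varepsilon)(r+1)=(1+1/\ell)(r+1).\qquad∎$$

**Proof of Theorem B.** Apply Lemma 4, and then apply Lemma 6 to each generation, conditionally on the preceding ones. Note that $K/6\ge e^3$. As long as no application fails, induction on $j\le\ell$ shows that generation $j$ satisfies

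$$\lambda_j\ge\min\big(e^{3(j-\ell)},\tfrac16\big),\qquad b_j\le3B,\qquad r_j\le(1+1/\ell)^j(16\ell+j)\le17e\ell<50\ell.$$

So the hypotheses of Lemma 6 persist, and $\lambda_\ell\ge1/6$. The total failure probability is at most $e^{-1.3\ell}+5\ell e^{-3\ell}\le e^{-\ell}$. ∎

## 5. Proofs of Theorem A and Corollary C

Let $H\le\mathrm{Sym}(\Omega)$. Call a random element $g\in H$ *$k$-spread in $H$* if

$$\Pr[x^g=y]\ge\frac1{2|x^H|}\qquad\text{for all }x\in\Omega^k\text{ and }y\in x^H.$$

Repeating coordinates shows that a $k$-spread element is $j$-spread for $1\le j\le k$.

Apply Theorem B to $X=\Omega^k$, with $e^\ell\ge n^k$, and suppose that it succeeds. Let $g$ be a product of $12\ell$ independent samples from the final lazy measure. On $W$, the mean of $g$ has norm at most $(5/6)^{12\ell}\le e^{-2\ell}$. Thus, for $y\in x^G$,

$$\Big|\Pr[x^g=y]-\frac1{|x^G|}\Big|\le e^{-2\ell}\le\frac1{2|X|}.$$

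Hence, after preprocessing in time $O(n(d\ell+\ell^8))$, we can draw independent $k$-spread elements of $G$ in time $O(n\ell)$ each.

The next lemma adapts the usual constructions of shallow transversals and of stabilizer elements to this weak form of randomness.

**Lemma 7.** Let $H\le\mathrm{Sym}(\Omega)$, $\alpha\in\Omega$ and $O=\alpha^H$.

1. From $q$ independent $1$-spread elements of $H$ one can build, in time $O(nq)$, a transversal $(t_\beta)_{\beta\in O}$ in which any image $\gamma^{t_\beta}$ is computable in time $O(q)$. The construction fails to cover $O$ with probability at most $n^2(3/4)^q$.
2. Fix such a transversal. If $g$ is $(k+1)$-spread in $H$, then $h=g\,t_{\alpha^g}^{-1}$ is $k$-spread in $H_\alpha$.

*Proof.* (1) Call the elements $g_1,\dots,g_q$. Put $A_0=\{\alpha\}$ and $A_i=A_{i-1}\cup A_{i-1}^{g_i}$. For each new point, record $i$ and its preimage under $g_i$. Following these records expresses $t_\beta$ as a word of length at most $q$ for each $\beta\in A_q$.

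Condition on $A_{i-1}$. Write $a=|A_{i-1}|$ and $o=|O|$, and let $z\le a$ be the number of new points. Each point of $O\setminus A_{i-1}$ is added with probability at least $a/(2o)$. So $\mathbb Ez\ge a(o-a)/(2o)$. The potential $\varphi=o/a-1$ decreases by

$$\frac{oz}{a(a+z)}\ge\frac{oz}{2a^2},$$

whose expectation is at least $\varphi/4$. Initially $\varphi<n$, and a nonzero value of $\varphi$ is at least $1/n$. Markov's inequality gives the claim.

(2) Clearly $h\in H_\alpha$. For $x\in\Omega^k$ and $y\in x^{H_\alpha}$,

$$\Pr[x^h=y]=\sum_{\beta\in O}\Pr\big[(\alpha,x)^g=(\alpha,y)^{t_\beta}\big]\ge\frac{|O|}{2|(\alpha,x)^H|}=\frac1{2|x^{H_\alpha}|}.\qquad∎$$

**Proof of Theorem A.** Choose $\ell$ and $q$ to be sufficiently large constant multiples of $\log n$, and proceed as follows.

1. Run the program of Theorem B on the input permutations. We analyze it for $X=\Omega^2$, but each group operation takes only $O(n)$ time.
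2. Build a transversal from $q$ samples by Lemma 7(1). Abort if it does not cover $\Omega$.
3. Convert $q$ fresh samples into elements $h_1,\dots,h_q\in G_\alpha$ by Lemma 7(2). Compute the orbits of $\langle h_1,\dots,h_q\rangle$.
4. Run the contraction algorithm, with these orbits on $V$ as the initial classes.

Step 1 takes time $O(dn\log n+n\log^8n)$. Steps 2–4 take time $O(n\log^2n)$.

Suppose that steps 1 and 2 succeed. Then the $h_i$ are independent and $1$-spread in $G_\alpha$. If a set $A$ is at most half of a $G_\alpha$-orbit, a given point of $A$ is mapped outside $A$ with probability at least $1/4$. By Lemma 3, step 3 finds the orbits of $G_\alpha$, except with probability $n(7/8)^q$. In that case Lemmas 1 and 2 show that step 4 finds exactly the minimal blocks through $\alpha$. The total failure probability is at most

$$e^{-\ell}+n^2(3/4)^q+n(7/8)^q\le n^{-c}.$$

This proves part 2.

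For part 1, take the first reported class $C$ and test whether $\Delta=C\cup\{\alpha\}$ is a block. To do so, enumerate the images of $\Delta$ by breadth-first search under the generators. Using labels on the points, check that each image equals an earlier one or is disjoint from all earlier ones. There are at most $n/|\Delta|$ disjoint images, so the test takes time $O(dn)$.

The initial classes always lie inside $G_\alpha$-orbits, whatever the random choices. So if the test passes, $\Delta$ is a minimal block by Lemma 2(1), and $G$ is primitive exactly when $\Delta=\Omega$. If the test fails or step 2 aborts, start again. The expected number of attempts is at most $2$. ∎

**Proof of Corollary C.** Let $k\le n$. Use $X=\Omega^k$, with $\ell=\Theta(k\log n)$ and $q=\Theta(\log n)$. Fix distinct points $\alpha_1,\dots,\alpha_k$, and let $G_i$ be the pointwise stabilizer of the first $i$ of them.

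For $i=0,\dots,k-1$, pass fresh samples through the $i$ transversals already built, as in Lemma 7(2). This yields $(k-i)$-spread elements of $G_i$. Use $q$ of them to build a transversal at $\alpha_{i+1}$. If it does not cover $\Omega\setminus\{\alpha_1,\dots,\alpha_i\}$, answer "no". If all $k$ stages succeed, answer "yes".

In the latter case the transversals prove that $G$ is $k$-transitive. A $k$-transitive group is rejected with probability at most $e^{-\ell}+kn^2(3/4)^q\le n^{-c}$. The time after preprocessing is $O(nk^2\log^2n)$.

By the classification of finite simple groups, a group of degree $n\ge8$ is $6$-transitive if and only if it contains $A_n$ [10]. This gives the second test, smaller degrees being handled directly. ∎

## 6. Proof of Theorem D

Let the two tuples act on disjoint sets $\Omega$ and $\Omega'$. Let $s_i$ act on $\Omega\sqcup\Omega'$ as the $i$-th permutation of each tuple, and put $G=\langle s_1,\dots,s_d\rangle$. We seek a *$G$-isomorphism*: a bijection $\phi:\Omega\to\Omega'$ with $\phi(x^g)=\phi(x)^g$ for all $x$ and $g$.

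The case $n=1$ is trivial. Otherwise fix $\alpha\in\Omega$. We either solve the instance, or reduce it to one with at most half the degree and the same value of $dn$.

**Step 1: find $h\in G$ that fixes $\alpha$ and is nontrivial on $\Omega$.** We use the cube construction of [5, 6], stopped early. Maintain $x_1,\dots,x_j\in G$, starting with $j=0$, such that the $2^j$ products in

$$\mathcal C=\{x_1^{e_1}\cdots x_j^{e_j}:e_i\in\{0,1\}\}$$

have distinct restrictions to $\Omega$. The set $D=\alpha^{\mathcal C^{-1}\mathcal C}$ is computable in time $O(n(j+1))$ by the construction in Lemma 7(1), applied to $x_j^{-1},\dots,x_1^{-1},x_1,\dots,x_j$. This also gives a word $t_\beta$ of length at most $2j$ for each $\beta\in D$.

While $2^j\le n$ and $D\ne\Omega$, choose $\beta\in D$ and a generator $s$ with $\beta^s\notin D$, and append $x_{j+1}=t_\beta s$. On $\Omega$, this element agrees with no member of $\mathcal C^{-1}\mathcal C$. So $\mathcal C$ and $\mathcal Cx_{j+1}$ have no common restriction, and the invariant is preserved. The loop takes time $O(n\log^2n+dn\log n)$ and ends in one of two ways.

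- **Case $n<2^j\le2n$.** Compute $\alpha^u$ for all $u\in\mathcal C$. Two distinct elements $u,v$ give the same image. Take $h=uv^{-1}$.
- **Case $D=\Omega$.** Pick any $\alpha'\in\Omega'$ and define $\phi(\beta)=(\alpha')^{t_\beta}$. If $\phi$ commutes with all generators, it is onto by transitivity, and we are done. Otherwise $\phi(\beta)^s\ne\phi(\beta^s)$ for some $\beta$ and some generator $s$. Then $h=t_\beta s\,t_{\beta^s}^{-1}$ fixes $\alpha$ and moves $\alpha'$. If $h$ is trivial on $\Omega$, no isomorphism exists. Otherwise $h$ is as required.

**Step 2: descend to a block.** Regard $\Omega\sqcup\Omega'$ as an automaton with letters $s_1,\dots,s_d$, whose accepting states are the fixed points of $h$. Hopcroft's algorithm [13] computes its state equivalence in time $O(dn\log n)$:

$$x\approx y\iff\text{for all }g\in G,\ h\text{ fixes }x^g\text{ exactly when it fixes }y^g.$$

This relation is $G$-invariant, and every $G$-isomorphism satisfies $\phi(x)\approx x$.

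Write the class of $\alpha$ as $\Delta\sqcup\Delta'$, with $\Delta\subseteq\Omega$ and $\Delta'\subseteq\Omega'$. If $\Delta'$ is empty, no isomorphism exists. Otherwise $G$ permutes the classes transitively. If there are $z$ classes, then $|\Delta|=|\Delta'|=n/z$. Also $z\ge2$, because $h$ fixes some points of $\Omega$ and moves others.

The stabilizer $H$ of the class $\Delta\sqcup\Delta'$ is transitive on $\Delta$ and on $\Delta'$. A $G$-isomorphism restricts to an $H$-isomorphism $\Delta\to\Delta'$. Conversely, an $H$-isomorphism $\psi$ extends to a $G$-isomorphism by $\phi(x^g)=\psi(x)^g$ for $x\in\Delta$. This is well defined, since $x^g=y^{g'}$ with $x,y\in\Delta$ implies $g(g')^{-1}\in H$.

**Step 3: recurse.** A spanning tree for the action of the generators on the classes gives, for each class $E$, an element $u_E$ mapping $\Delta\sqcup\Delta'$ to $E$. We store only the restriction of $u_E$ to $\Delta\sqcup\Delta'$ and the inverse of that restriction. Following the tree, all of these are computed in time $O(n)$.

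By Schreier's lemma, the $dz$ elements $u_E\,s\,u_{E^s}^{-1}$ generate $H$. Their restrictions to $\Delta\sqcup\Delta'$ are computed in total time $O(dn)$. They form an equivalent transitive instance of degree $n/z$ with $dz$ generators. A solution of that instance extends to the original one in time $O(n)$.

There are at most $\log_2n$ reductions, and the product of the degree and the number of generators is always $dn$. Level $i$ costs $O(2^{-i}n\log^2n+dn\log n)$. The total is $O(dn\log^2n)$. ∎

## 7. Limitations

Theorem A is randomized, whereas the algorithms of [2, 7, 8, 18] are deterministic. I do not obtain a deterministic subquadratic primitivity test for all groups. The exponent $8$ and the constants in Theorem B have not been optimized, and the program is not intended for practical use with these parameters.

## References

1. X. Allamigeon, *On the complexity of strongly connected components in directed hypergraphs*, Algorithmica 69 (2014); arXiv preprint, December 2011.
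2. M. D. Atkinson, *An algorithm for finding the blocks of a permutation group*, Math. Comp. 29 (1975).
3. L. Babai, *Local expansion of vertex-transitive graphs and random generation in finite groups*, STOC 1991.
4. L. Babai, G. Cooperman, L. Finkelstein, E. Luks, Á. Seress, *Fast Monte Carlo algorithms for permutation groups*, J. Comput. System Sci. 50 (1995).
5. L. Babai, G. Cooperman, L. Finkelstein, Á. Seress, *Nearly linear time algorithms for permutation groups with a small base*, ISSAC 1991.
6. L. Babai, E. Szemerédi, *On the complexity of matrix group problems I*, FOCS 1984.
7. R. Beals, *Computing blocks of imprimitivity for small-base groups in nearly linear time*, in Groups and Computation, DIMACS Series 11 (1993).
8. R. Beals, *Finding blocks of imprimitivity when there is a small-base action on blocks*, arXiv:2502.01884 (2025).
9. A. Brodnik, A. Malnič, R. Požar, *The simultaneous conjugacy problem in the symmetric group*, Math. Comp. 90 (2021); arXiv:1907.07889.
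10. P. J. Cameron, *Finite permutation groups and finite simple groups*, Bull. London Math. Soc. 13 (1981).
11. F. Celler, C. Leedham-Green, S. Murray, A. Niemeyer, E. O'Brien, *Generating random elements of a finite group*, Comm. Algebra 23 (1995).
12. J. D. Dixon, *Generating random elements in finite groups*, Electron. J. Combin. 15 (2008).
13. J. Hopcroft, *An $n\log n$ algorithm for minimizing states in a finite automaton*, in Theory of Machines and Computations (1971).
14. K. Kawarabayashi, B. Mohar, R. Nedela, P. Zeman, *Automorphism groups of maps in linear time*, arXiv:2008.01616.
15. R. Peng, D. Spielman, *An efficient parallel solver for SDD linear systems*, STOC 2014.
16. O. Reingold, *Undirected connectivity in log-space*, J. ACM 55 (2008).
17. E. Rozenman, S. Vadhan, *Derandomized squaring of graphs*, RANDOM 2005.
18. M. Schönert, Á. Seress, *Finding blocks of imprimitivity in small-base groups in nearly linear time*, ISSAC 1994.
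19. J. A. Tropp, *Freedman's inequality for matrix martingales*, Electron. Commun. Probab. 16 (2011).
20. W. R. Unger, *Fast detection of giant permutation groups*, arXiv:1905.09431.
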